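\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ddc}{dd^c}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The limit empirical spectral distribution of matrix polynomials\\ in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limit empirical spectral distribution (ESD) of random multiparameter eigenvalue problems, square or rectangular, as the size $n$ of the matrices tends to infinity. The matrix polynomials depend on $d$ complex parameters and have fixed degree. Each is the sum of a deterministic part and a random part, whose i.i.d.\ entries need only have zero mean and finite variance and may be discrete. Such a problem has about $n^d$ eigenvalues in $\C^d$. For $d\ge2$ they are not the zeros of a determinant, and Girko's method does not apply. We prove that the ESD converges almost surely to a complex Monge--Amp\`ere measure, whose potentials are explicit and do not depend on the distribution of the entries. The circular law is a special case with $d=1$. As an application we extend the circular law to $n\times(n+d-1)$ matrices, and we compute the limit density in closed form for $d=2$.
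\end{abstract}

\section{Introduction}\label{sec:intro}

The circular law states that the eigenvalues of an $n\times n$ matrix with i.i.d.\ entries of mean $0$ and variance $1/n$ fill the unit disk uniformly as $n\to\infty$. For a pencil of two such matrices, the limit is uniform on the Riemann sphere. Barbarino and Noferini \cite{BN} extended the second statement to matrix polynomials of any degree, with a limit that depends only on the variances of the coefficients. These theorems share one mechanism, which goes back to Girko \cite{Gi}. The eigenvalues are the zeros of $\det P(z)$, so their limit distribution is the Laplacian of the limit of $n^{-1}\ln|\det P(z)|$.

This mechanism is now well understood. It gives the circular law and its deformations under a second moment assumption \cite{TV,TVK}, limit laws for monic matrix polynomials with correlated coefficients \cite{SZ26}, and convergence to the Brown measure for polynomials in Ginibre matrices \cite{Han}. All of these results concern a single spectral parameter.

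Many eigenvalue problems have several. Separation of variables in boundary value problems leads to Atkinson's problem, in which $d$ square matrices depending on $d$ parameters must be singular simultaneously \cite{At}. The Heine--Stieltjes problem and the identification of linear systems lead to the rectangular problem, in which one $n\times(n+d-1)$ matrix depending on $d$ parameters must lose rank \cite{HKP,SS}. We ask what replaces the circular law, and Girko's principle, for these problems.

One definition covers both. Fix positive integers $d_1,\dots,d_\ell$ with sum $d$. Let $P_i(z)$ be a matrix polynomial in $z\in\C^d$ of total degree at most $k$ and of size $n\times m_i$, where $m_i=n+d_i-1$. A point $\lambda\in\C^d$ is an \emph{eigenvalue} of $P=(P_1,\dots,P_\ell)$ if $\rank P_i(\lambda)<n$ for every $i$, that is, if
\begin{equation}\label{eq:system}
v_i^TP_i(\lambda)=0,\qquad i=1,\dots,\ell,
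\end{equation}
for some $v=(v_1,\dots,v_\ell)\in(\CP^{n-1})^\ell$. Atkinson's problem is the case $\ell=d$, and the rectangular problem is the case $\ell=1$. By B\'ezout's theorem, \eqref{eq:system} has at most
\[
\mathcal N=k^d\prod_{i=1}^\ell\binom{m_i}{d_i}\sim\frac{(nk)^d}{d_1!\cdots d_\ell!}
\]
isolated solutions $(\lambda,v)$, counted with multiplicity, and a generic problem has exactly $\mathcal N$. The \emph{empirical spectral distribution} (ESD) of $P$ is
\[
\mu_P=\frac1{\mathcal N}\sum_{(\lambda,v)}\delta_\lambda ,
\]
where the sum runs over the isolated solutions with their multiplicities.

The closest earlier work in several variables concerns a different regime, in which the size is fixed and the degree tends to infinity. Common zeros of random polynomials were shown to equidistribute for Gaussian coefficients in \cite{BS}, building on \cite{SZ99}. Coefficients with bounded density are treated in \cite{Bay}, and Kac systems with Bernoulli coefficients in \cite{BC}. For degeneracy sets of random sections, see \cite{BCLM}. When all the coefficients are centered complex Gaussians, the expected ESD can be computed by integral geometry, as in \cite{EK}. Deterministic rectangular Toeplitz matrices are studied in \cite{AS}. We are not aware of a limit theorem for the ESD as $n\to\infty$ for any $d\ge2$.

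There are two obstructions. First, the Laplacian must be replaced by a nonlinear operator, which is not continuous under the $L^1_{loc}$ convergence that Girko's method provides. Second, the eigenvalues of a rectangular problem are not cut out by $d$ determinants. For example, when $d=2$ only about half of the common zeros of two maximal minors are eigenvalues. We show that the log-determinant nevertheless governs the spectrum, through the complex Monge--Amp\`ere operator.

Our two main results follow. We write $\ddc=\frac{\ii}{\pi}\partial\bar\partial$.

\begin{theorem}\label{thm:main}
Fix $k,r\ge1$ and $d_1,\dots,d_\ell$. For $i=1,\dots,\ell$ consider the $n\times m_i$ matrix polynomials
\begin{equation}\label{eq:model}
P_i(z)=D_i(z)+\frac1{\sqrt n}\sum_{j=1}^r p_{ij}(z)\,C_{ij},\qquad z\in\C^d,
\end{equation}
under the following assumptions.
\begin{itemize}
\item $D_i$ is deterministic and has degree at most $k$. The spectral norms of its coefficients are bounded uniformly in $n$.
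\item The $p_{ij}$ are fixed scalar polynomials of degree at most $k$, and $\sigma_i(z)=(\sum_j|p_{ij}(z)|^2)^{1/2}$ has no zero in $\C^d$.
\item The $C_{ij}$ are the top left corners of independent infinite arrays. The entries of the array $(i,j)$ are i.i.d.\ copies of a real or complex random variable $\xi_{ij}$ with zero mean and unit variance.
\item As $n\to\infty$, the function
\begin{equation}\label{eq:Un}
U_{i,n}(z)=\frac12\sup_{t>0}\Big\{\frac1n\ln\det\big(D_i(z)D_i(z)^*+t\,\sigma_i(z)^2I_n\big)-t\Big\}
\end{equation}
converges pointwise to a function $U_i(z)$.
\end{itemize}
Then the $U_i$ are continuous and plurisubharmonic. Almost surely, \eqref{eq:system} has finitely many solutions over any given ball for all large $n$, and $\mu_P$ converges vaguely on $\C^d$ to
\[
\mu=\frac1{k^d}\,(\ddc U_1)^{d_1}\wedge\dots\wedge(\ddc U_\ell)^{d_\ell}.
\]
If $U_i(z)\ge k\ln|z|-O(1)$ for every $i$, then $\mu$ is a probability measure and the convergence is weak.
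\end{theorem}

The last assumption only names the limit. The functions $U_{i,n}$ are locally bounded and equicontinuous, so it always holds along a subsequence.

The second result concerns the eigenvalues of a rectangular matrix in the sense of \cite{SS}. For $a=1,\dots,d$, let $J_a$ be the $n\times(n+d-1)$ matrix with ones in the positions $(s,s+a-1)$ and zeros elsewhere. The eigenvalues of an $n\times(n+d-1)$ matrix $X$ are the points $z\in\C^d$ where $X-z_1J_1-\dots-z_dJ_d$ loses rank.

\begin{theorem}\label{thm:circ}
Let $C$ be the $n\times(n+d-1)$ corner of an infinite array of i.i.d.\ random variables with zero mean and unit variance. Almost surely, the ESD of $C/\sqrt n$ converges weakly to the probability measure $(\ddc U)^d$, where
\begin{equation}\label{eq:Ucirc}
U(z)=\frac12\sup_{t>0}\Big\{\frac1{2\pi}\int_0^{2\pi}\ln\Big(\Big|\sum_{a=1}^dz_ae^{\ii(a-1)\theta}\Big|^2+t\Big)\,d\theta-t\Big\}.
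\end{equation}
For $d=1$ this is the circular law. For $d=2$ it is the measure on $\C^2$ with density
\begin{equation}\label{eq:density}
\frac2{\pi^2}\left(1-\frac{|z_1|^2+|z_2|^2}{\sqrt{1+4|z_1z_2|^2}}\right)\quad\text{if }\ \big||z_1|^2-|z_2|^2\big|<1,\qquad 0\quad\text{otherwise.}
\end{equation}
\end{theorem}

The novelty lies in the case $d\ge2$. For $d=1$, Theorem \ref{thm:main} is within reach of Girko's method, and \eqref{eq:Un} is the known formula for the log-determinant of a circular element plus a free operator; see \cite{Zh}.

In the proof we impose the equations \eqref{eq:system} one column at a time. While a small fraction of the columns is still missing, the left kernels form smooth vector bundles. Their curvature defines a substitute for the ESD, and we show that this substitute is close to a Monge--Amp\`ere measure. We then show that the remaining columns barely move it. For the very last ones we combine the inverse Littlewood--Offord theorem of Tao and Vu with an isoperimetric estimate on algebraic curves.

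The paper is organized as follows. Section \ref{sec:background} collects the background on multiparameter problems, currents and probability. Sections \ref{sec:main} and \ref{sec:circ} prove the two theorems, and Section \ref{sec:main} also works out some examples. Section \ref{sec:further} lists open questions. The technical lemmata are stated and proved in the three appendices.

\section{Mathematical background}\label{sec:background}

We write $\|G\|$, $\|G\|_F$ and $s_j(G)$ for the spectral norm, the Frobenius norm and the singular values of a matrix $G$. The submatrix formed by its first $q$ columns is $G^{[q]}$. The open ball of radius $R$ centered at $0$ in $\C^d$ is $B_R$.

Throughout we fix $R\ge1$, the ball $B=B_{2R}$, and a real test function $\vf\in C_c^\infty(B_R)$. For $0<\ve<1/4$ we set
\[
n_\ve=n-\lfloor\ve n\rfloor,\qquad n_*=n-\lceil n^{0.99}\rceil .
\]
The positive constants $C,c,\kappa$ may depend on the model, on $R$ and on $\vf$, but not on $n$ or $\ve$. ``Eventually'' means almost surely for all large $n$.

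\subsection{Multiparameter matrix polynomials}\label{sec:cycles}

Let $\mathcal X=\CP^d\times(\CP^{n-1})^\ell$, which has dimension $\sum_im_i$. Let $H,H_1,\dots,H_\ell$ be the hyperplane classes of its factors. Let $\omega,\omega_1,\dots,\omega_\ell$ be the corresponding Fubini--Study forms, so that $\omega_i=\ddc\ln\|v_i\|$. We write $\omega_0$ for the Euclidean K\"ahler form of $\C^d$; on $B$ we have $\omega_0\le C\omega$. After homogenization, a column $x(z)$ of $P_i(z)$ gives an equation $v_i^Tx(z)=0$ of class $kH+H_i$.

For $\q=(q_1,\dots,q_\ell)$ with $0\le q_i\le m_i$, we construct an effective algebraic cycle $W_\q$ in $\mathcal X$. It represents, over $B$, the solutions of the equations given by the first $q_i$ columns of each $P_i$. Start from $W_{\mathbf 0}=\mathcal X$. Given $W_\q$, let $x$ be column $q_i+1$ of $P_i$. We call the step $\q\to\q+\e_i$ \emph{proper} if $v_i^Tx(z)$ does not vanish identically on any component of $W_\q$. In that case, $W_{\q+\e_i}$ is obtained by intersecting $W_\q$ with this hypersurface and deleting the components that have no point over $B$.

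Over $B$, the cycle $W_\q$ is the zero cycle of the imposed equations, whatever their order. If all the steps up to $\mathbf m=(m_1,\dots,m_\ell)$ are proper, then \eqref{eq:system} has finitely many solutions over $B$, and $W_{\mathbf m}$ lists them with their multiplicities.

Put $\Lambda_\q=\bigwedge_i\omega_i^{m_i-q_i}$ and
\[
\mu_\q(\vf)=\int_{W_\q}\vf(z)\,\Lambda_\q,\qquad\text{so that}\qquad\mu_{\mathbf m}(\vf)=\mathcal N\int\vf\,d\mu_P .
\]
The class of an effective cycle in $\mathcal X$ has nonnegative integer coefficients in the monomials in $H,H_1,\dots,H_\ell$; see \cite{Fu} for the intersection theory used here. Hence the class of $W_\q$ is bounded coefficientwise by $\prod_i(kH+H_i)^{q_i}$. Since $H^{d+1}=0$, it follows that $W_\q$ has at most $Cn^d$ components, and that
\begin{equation}\label{eq:bezout}
\int_{W_\q}\Lambda_\q\le Cn^d,\qquad\int_{W_\q}\omega\wedge\Lambda_{\q+\e_i}\le Cn^{d-1}.
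\end{equation}

\subsection{Currents and Monge--Amp\`ere measures}

The facts in this subsection are standard; see \cite{BT} and \cite[Chapter III]{De}.

Consider a proper step with new column $x$, and let $u(z,v)=\ln(|v_i^Tx(z)|/\|v_i\|)$. Over $\C^d$, the Poincar\'e--Lelong formula says that $\ddc u+\omega_i$ is the current of integration on the new hypersurface. Therefore
\begin{equation}\label{eq:step}
\mu_{\q+\e_i}(\vf)-\mu_\q(\vf)=\int_{W_\q}u\,\ddc\vf\wedge\Lambda_{\q+\e_i}.
\end{equation}
By Stokes' theorem, adding a constant to $u$ does not change the right side.

We also use Crofton's formula. Cut $W_\q$ with independent, uniformly distributed hyperplanes in the spaces $\CP^{n-1}$, one for each factor of $\Lambda_{\q+\e_i}$. The result is almost surely a curve $Z$, and
\begin{equation}\label{eq:crofton}
\E_Z[Z]=[W_\q]\wedge\Lambda_{\q+\e_i},\qquad\int_Z\omega\le Cn^{d-1},\qquad\int_Z\omega_i\le Cn^d .
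\end{equation}
The two inequalities follow from \eqref{eq:bezout}.

For locally bounded plurisubharmonic (psh) functions $V_1,\dots,V_d$, the product $\ddc V_1\wedge\dots\wedge\ddc V_d$ is a well-defined positive measure. For smooth $V$, the measure $(\ddc V)^d$ has density $d!\,\pi^{-d}\det(2\,\partial_a\bar\partial_bV)$.

\begin{lemma}[Chern--Levine--Nirenberg estimates]\label{lem:CLN}
Let $V_a,V_a'$ be psh on $B$ and bounded in modulus by $K$. Then $\bigwedge_a\ddc V_a$ has mass at most $C_K$ on $B_R$, and
\[
\Big|\int\vf\,\Big(\bigwedge_a\ddc V_a-\bigwedge_a\ddc V_a'\Big)\Big|\le C_K\max_a\sup_B|V_a-V_a'| .
\]
\end{lemma}

If each $V_a$ is psh on $\C^d$ and $V_a-\frac k2\ln(1+|z|^2)$ is bounded, then $\bigwedge_a\ddc V_a$ has total mass $k^d$.

\subsection{Probability theory}

By the strong law of large numbers,
\begin{equation}\label{eq:frob}
\|C_{ij}\|_F\le2n\quad\text{eventually.}
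\end{equation}
On this event, $\|P_i(z)\|_F\le C\sqrt n$ and $\|P_i(z)-P_i(z')\|_F\le C\sqrt n\,|z-z'|$ on $\overline B$.

For a random variable $\xi$ with i.i.d.\ copies $\xi_s$, and for $v\in\C^n$, define the small ball probability
\[
\mathcal Q_\beta(v)=\sup_{w\in\C}\Prob\Big(\Big|\sum_sv_s\xi_s-w\Big|\le\beta\Big).
\]

\begin{theorem}\label{thm:tools}
The following results hold.
\begin{enumerate}
\item (Talagrand; see \cite{Le}.) If $Y$ has independent complex entries bounded by $K$, and $F$ is convex and $1$-Lipschitz, then $\Prob(|F(Y)-\E F(Y)|\ge t)\le Ce^{-ct^2/K^2}$ with absolute constants.
\item (Hypercontractivity; see \cite{Ja}.) On polynomials of bounded degree in Gaussian variables, the $L^p$ norms, $1\le p<\infty$, are equivalent, with constants independent of the number of variables.
\item (Matrix Bernstein inequality \cite{Tr}.) If an $n\times m$ matrix $Y$ with $m\ge n$ has independent centered entries, bounded by $K$ and of variance at most $1$, then $\Prob(\|Y\|\ge t)\le2m\exp(-ct^2/(m+Kt))$.
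\item (Tao and Vu \cite[Lemma 2.4 and Theorem 3.2]{TV}.) Let $\xi$ have finite nonzero variance, and let $0<\eta\le1$. Let $\beta\ge\exp(-n^{\eta/2})$ and $p=n^{-O(1)}$. For large $n$, the set of unit vectors $v\in\C^n$ with $\mathcal Q_\beta(v)\ge p$ has a $\beta$-net, in the $\ell^\infty$ norm, of cardinality at most $n^{(-1/2+\eta)n}p^{-n}+e^{o(n)}$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}: Empirical spectral distribution of multiparameter problems, in the limit $n\to\infty$}\label{sec:main}

We follow $\mu_\q(\vf)$ as every $q_i$ increases from $n_\ve$ to $n_*$, and then to $m_i$. By Lemma \ref{lem:dist}, eventually each $P_i^{[n_*]}$ has full column rank on $B$. So all the steps with $q_i\le n_*$ for every $i$ are proper, and Lemma \ref{lem:kernel} describes the corresponding cycles.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: the initial measure.}
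Let $\q=(n_\ve,\dots,n_\ve)$, $G_i=P_i^{[n_\ve]}$ and $L_i=\frac12\ln\det G_i^*G_i$. By the Cauchy--Binet formula, $L_i$ is the logarithm of the norm of a holomorphic vector, so it is psh. By Lemma \ref{lem:potential}, the convergence $U_{i,n}\to U_i$ is uniform on $B$, and eventually
\begin{equation}\label{eq:LU}
\sup_B\big|L_i/n-U_i\big|\le C\ve\ln(1/\ve).
\end{equation}
As $\ve$ and $R$ are arbitrary, $U_i$ is continuous and psh on $\C^d$.

Fix $z_0\in B$. By Lemma \ref{lem:kernel} with $\gamma_i=d_i$, the measure $\mu_\q$ is given at $z_0$ by the form
\[
\E\bigwedge_i\frac{\theta_i^{d_i}}{d_i!},\qquad
\theta_i=\frac{\ii}{2\pi}\sum_{a,b}y_i^*A_{ib}^*A_{ia}y_i\;dz_a\wedge d\bar z_b,\qquad\E\theta_i=\ddc L_i(z_0).
\]
Here the $y_i$ are independent standard complex Gaussian vectors, and $\E$ acts on them only. By Lemmata \ref{lem:kernel} and \ref{lem:derivative}, almost surely $\|A_{ia}\|\le\alpha_n\sqrt n$ with $\alpha_n\to0$, uniformly in $z_0$.

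Let $\Gamma=n\omega_0+\sum_i\ddc L_i$, and choose linear coordinates in which $\Gamma(z_0)$ is the standard form. Consider the matrices $A_{ia}$ in these coordinates. They satisfy $\|A_{ia}\|_F\le C$ because $\Gamma\ge\ddc L_i$, and $\|A_{ia}\|\le C\alpha_n$ because $\Gamma\ge n\omega_0$. So each coefficient of $\theta_i$ has mean $O(1)$, and standard deviation at most $C\|A_{ib}^*A_{ia}\|_F\le C\alpha_n$. Item 2 of Theorem \ref{thm:tools} and H\"older's inequality give
\[
\Big|\E\bigwedge_i\theta_i^{d_i}-\bigwedge_i(\ddc L_i)^{d_i}\Big|\le C\alpha_n\,\Gamma^d
\]
at $z_0$, an inequality that does not depend on the coordinates.

By \eqref{eq:LU} and Lemma \ref{lem:CLN}, $\int_{B_R}\Gamma^d\le Cn^d$. The same two facts allow us to replace $L_i/n$ by $U_i$. We conclude that, almost surely,
\begin{equation}\label{eq:step1}
\limsup_{n\to\infty}\Big|\frac{\mu_{(n_\ve,\dots,n_\ve)}(\vf)}{\mathcal N}-\int\vf\,d\mu\Big|\le C\ve\ln(1/\ve).
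\end{equation}

\medskip
\emph{Step 2: the columns up to $n_*$.}
Consider a step $\q\to\q+\e_i$ in which all the entries of both vectors lie in $[n_\ve,n_*]$. Let $x$ be the new column and $\rho=n-q_i$. Let $\delta(z)$ be the distance from $x(z)$ to the span of the previous columns of $P_i(z)$.

Parametrize the fiber of $W_\q$ over $z_0$ by Gaussian vectors, as in Lemma \ref{lem:kernel}. Then $v_i^Tx(z_0)=\delta(z_0)g$, where $g$ is a standard complex Gaussian, and $\|v_i\|=\|y_i\|$. Hence
\[
u+\tfrac12\ln n=\ln\big(\delta(z_0)\sqrt{n/\rho}\big)+\ln|g|-\ln\big(\|y_i\|/\sqrt\rho\big).
\]
The last two terms are bounded in $L^2$.

By Lemma \ref{lem:kernel}, integrating a function along this fiber against $\omega_0\wedge\Lambda_{\q+\e_i}$ amounts to taking its Gaussian expectation with a weight $Q$. This weight is a nonnegative polynomial of degree at most $2d-2$ in the Gaussian variables, so $\|Q\|_{L^2}\le C\,\E Q$. Replace $u$ by $u+\frac12\ln n$ in \eqref{eq:step}, and use $-C\omega_0\le\ddc\vf\le C\omega_0$. The Cauchy--Schwarz inequality in each fiber, followed by \eqref{eq:bezout}, gives
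\begin{equation}\label{eq:middle}
|\mu_{\q+\e_i}(\vf)-\mu_\q(\vf)|\le Cn^{d-1}\Big(1+\sup_B\big|\ln\big(\delta\sqrt{n/\rho}\big)\big|\Big).
\end{equation}

Lemma \ref{lem:dist} gives $\delta\ge c\sqrt{\rho/n}$ on $B$. Also $\delta\le X$, where $X=\sup_B\|x(z)\|$. So the bracket in \eqref{eq:middle} is at most $C+\ln(n/\rho)+\ln(1+X^2)$. By \eqref{eq:frob}, the sum of $X^2$ over all columns is at most $Cn$. Each $P_i$ contributes at most $\ve n$ steps, with distinct values $\rho\le\ve n$. Summing, and using the concavity of the logarithm, we obtain eventually
\begin{equation}\label{eq:step2}
|\mu_{(n_*,\dots,n_*)}(\vf)-\mu_{(n_\ve,\dots,n_\ve)}(\vf)|\le C\ve\ln(1/\ve)\,n^d .
\end{equation}

\medskip
\emph{Step 3: the last columns.}
Take $A=2d+4$ in Lemma \ref{lem:LO}, and let $A'$ be the resulting exponent. Let $\mathcal G_n$ be the event that the conclusions of Lemmata \ref{lem:dist} and \ref{lem:LO} hold for every $P_i$. It holds eventually, and it depends only on the matrices $P_i^{[n_*]}$.

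We impose the remaining $O(n^{0.99})$ columns in a fixed order. Consider one step $\q\to\q+\e_i$, with new column $x$. Condition on the previous columns, and suppose that $\mathcal G_n$ holds and that the previous steps were proper. Every point $(z,v)$ of $W_\q$ over $B$ satisfies $v_i^TP_i^{[n_*]}(z)=0$. Lemma \ref{lem:LO} therefore gives
\begin{equation}\label{eq:pointwise}
\Prob_x\big(u(z,v)<-A'\ln n\big)\le n^{-A}.
\end{equation}
Apply this at one point of each component of $W_\q$. It shows that the step is proper, except with probability $Cn^{d-A}$.

Let $Z$ be the random curve in \eqref{eq:crofton}, taken independent of $x$. Let $a(Z)$ be the $\omega_0$-area of the part of $Z$ over $B$ on which $u<-A'\ln n$. By \eqref{eq:pointwise} and Fubini's theorem, $\E_x\E_Za(Z)\le Cn^{d-1-A}$. Two applications of Markov's inequality show that
\begin{equation}\label{eq:goodZ}
\Prob_Z\big(a(Z)>n^{-d}\big)\le1/n,
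\end{equation}
except for a set of $x$ of probability $Cn^{2d-A}=Cn^{-4}$. By the Borel--Cantelli lemma, eventually all the steps are proper and satisfy \eqref{eq:goodZ}. This proves the finiteness assertion of the theorem.

Consider such a step. For almost every $Z$, the new equation has finitely many zeros on $Z$. Crofton's formula shows that $\mu_{\q+\e_i}(\vf)-\mu_\q(\vf)=\E_Z\,\mathcal I(Z)$, where
\[
\mathcal I(Z)=\sum_{Z\cap\{v_i^Tx=0\}}\vf-\int_Z\vf\,\omega_i=\int_Zu\,\ddc\vf .
\]
The first expression and \eqref{eq:crofton} give $|\mathcal I(Z)|\le Cn^d$ for almost every $Z$.

Suppose now that $a(Z)\le n^{-d}$. The function $\tilde u=u-\frac k2\ln(1+|z|^2)$ extends to $\mathcal X$, and $|\tilde u-u|\le C$ over $B$. On $Z$, the measure $\ddc\tilde u$ is the zero divisor minus $k\omega+\omega_i$, so its total variation is at most $Cn^d$. We apply Lemma \ref{lem:curve} to $\tilde u$, with $M=A'\ln n+C$, on the normalization of each component of $Z$ on which $z$ is not constant. The other components do not contribute to $\int_Zu\,\ddc\vf$. We get
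\[
\int_{Z\cap\{|z|<R\}}(-\tilde u-M-1)_+\,\omega_0\le Cn^d\,a(Z)\le C .
\]
Moreover $u\le\ln\|x(z)\|\le C\ln n$ over $B$, by \eqref{eq:frob}. Together with \eqref{eq:crofton}, these bounds give $|\mathcal I(Z)|\le Cn^{d-1}\ln n$.

In view of \eqref{eq:goodZ}, each step changes $\mu_\q(\vf)$ by at most $Cn^{d-1}\ln n$. Hence, eventually,
\begin{equation}\label{eq:step3}
|\mu_{\mathbf m}(\vf)-\mu_{(n_*,\dots,n_*)}(\vf)|\le Cn^{d-0.01}\ln n .
\end{equation}

\medskip
\emph{Step 4: conclusion.}
Add \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}, the last two divided by $\mathcal N$, and let $\ve\to0$ along a sequence. We find that $\int\vf\,d\mu_P\to\int\vf\,d\mu$ almost surely. Since $\mu_P$ has mass at most one, letting $R$ and $\vf$ run through countable families gives vague convergence.

Finally, $U_{i,n}\le\frac12\ln(\|D_i\|^2+\sigma_i^2)\le\frac k2\ln(1+|z|^2)+C$, because the supremum in \eqref{eq:Un} may be restricted to $t\le1$. If also $U_i\ge k\ln|z|-O(1)$ for every $i$, then $\mu$ has mass one. In that case no mass escapes, and the convergence is weak.
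\end{proof}

The limit depends on the random part only through the functions $\sigma_i$. We now evaluate it for some families of problems.

\begin{itemize}
\item \textbf{Kac, elliptic and Weyl polynomials.} Let $D_i=0$, and let the $p_{ij}$ be the monomials $\alpha_\nu z^\nu$, $|\nu|\le k$, with all $\alpha_\nu\neq0$. Then $U_i=\ln\sigma-\frac12$, and the limit is the probability measure
\[
\mu=\Big(\frac1{2k}\,\ddc\ln\sum_{|\nu|\le k}|\alpha_\nu|^2|z^\nu|^2\Big)^d .
\]
It is the same for square and for rectangular problems. For $d=1$ it is the measure found in \cite{BN} as $n\to\infty$. Kac weights are $\alpha_\nu=1$, and Weyl weights are $|\alpha_\nu|^2=k^{|\nu|}/\nu!$. For elliptic weights, defined by $\sigma^2=(1+|z|^2)^k$, the density is
\[
\frac{d!}{\pi^d\,(1+|z|^2)^{d+1}}
\]
for every $k$. In particular this is the limit for pencils all of whose coefficients are i.i.d.

\item \textbf{Atkinson problems with diagonal weights.} Let $\ell=d$ and $P_i(z)=C_i/\sqrt n-\sum_az_aB_{ia}$, where the $B_{ia}$ are diagonal and uniformly bounded. Suppose that the joint empirical distribution of the diagonal entries of $B_{i1},\dots,B_{id}$ converges to a measure $\tau_i$ on $\C^d$. Then $\mu=\ddc U_1\wedge\dots\wedge\ddc U_d$, with
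\[
U_i(z)=\frac12\sup_{t>0}\Big\{\int\ln\big(|z^Tw|^2+t\big)\,d\tau_i(w)-t\Big\}.
\]
\end{itemize}

\section{Proof of Theorem \ref{thm:circ}: The circular law for $n\times(n+d-1)$ matrices}\label{sec:circ}

Here $\ell=k=r=1$, $\sigma\equiv1$ and $D(z)=-\sum_az_aJ_a$. It remains to identify the potential and to compute its Monge--Amp\`ere measure.

\begin{proof}[Proof of Theorem \ref{thm:circ}]
Let $g_z(\theta)=\sum_az_ae^{\ii(a-1)\theta}$. The matrix $D(z)D(z)^*$ is, up to transposition, the $n\times n$ Toeplitz matrix with symbol $|g_z|^2$. By Szeg\H{o}'s theorem \cite{GS},
\[
\frac1n\ln\det\big(D(z)D(z)^*+tI_n\big)\longrightarrow\frac1{2\pi}\int_0^{2\pi}\ln(|g_z|^2+t)\,d\theta,
\]
uniformly for $t\in[\ve,2]$. Restricting the suprema in \eqref{eq:Un} and \eqref{eq:Ucirc} to this interval changes them by at most $\ve$; see \eqref{eq:Phi}. So the potentials converge to \eqref{eq:Ucirc}.

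Letting $t\to0$ shows that $U(z)$ is at least the logarithm of the Mahler measure of $g_z$. That logarithm is at least $\ln\max_a|z_a|-d\ln2$. Theorem \ref{thm:main} now gives weak convergence to the probability measure $(\ddc U)^d$.

For $d=1$ we find $U=(|z|^2-1)/2$ in the unit disk and $U=\ln|z|$ outside it. This is the potential of the circular law.

For $d=2$, put $x=|z_1|^2$, $y=|z_2|^2$ and $S=\sqrt{1+4xy}$. The integral in \eqref{eq:Ucirc} equals
\[
\ln\frac{x+y+t+\sqrt{(x+y+t)^2-4xy}}2 .
\]
This is a concave function of $t$, with derivative $((x+y+t)^2-4xy)^{-1/2}$. The derivative equals one at $t=S-x-y$, and this value is positive exactly when $|x-y|<1$. On that open set,
\[
2U=x+y-S+\ln\frac{1+S}2,\qquad
x\,\partial_x(2U)=x-\frac{S-1}2,\qquad y\,\partial_y(2U)=y-\frac{S-1}2 .
\]
For a function of $x$ and $y$, the determinant $\det(2\,\partial_a\bar\partial_bU)$ is the Jacobian of the last two expressions with respect to $(x,y)$. It equals
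\[
\Big(1-\frac yS\Big)\Big(1-\frac xS\Big)-\frac{xy}{S^2}=1-\frac{x+y}S .
\]
So $(\ddc U)^2$ has the density \eqref{eq:density} on $\{|x-y|<1\}$.

To compute the mass of this set, put $s=x-y$ and $w=x+y$. The mass is
\[
\int_{-1}^1\int_{|s|}^\infty\Big(1-\frac w{\sqrt{1+w^2-s^2}}\Big)\,dw\,ds=\int_{-1}^1(1-|s|)\,ds=1 .
\]
Therefore the complement carries no mass.
\end{proof}

The last computation also shows that $|z_1|^2-|z_2|^2$ has the triangular distribution on $[-1,1]$ in the limit. In contrast with the circular law, the support is unbounded.

\section{Further Work}\label{sec:further}

We have kept the degree and the number of parameters fixed. The estimates above are not uniform in $k$, and we have not treated the regime in which $k$ grows with $n$.

A second question concerns larger rank drops. For instance, a square matrix polynomial in four variables generically has corank two at finitely many points. One may expect the same Monge--Amp\`ere limit. Each column then imposes several equations at once, and Step 3 would need a replacement.

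It would also be interesting to allow structured coefficients, and to find the local statistics of the eigenvalues. The latter should define analogues of the Ginibre point process in $\C^d$.

\appendix

\section{Appendix: Matrix Theory}

This appendix describes the left kernels of matrix polynomials of full column rank. The formula is the classical expression of Segre forms as fiber integrals (see \cite{Gu}), rewritten as a Gaussian expectation.

\begin{lemma}\label{lem:kernel}
Suppose that $q_i<n$ and that $G_i=P_i^{[q_i]}$ has full column rank on $B$, for every $i$. Put $\rho_i=n-q_i$ and $L_i=\frac12\ln\det G_i^*G_i$. Then all the steps leading to $\q$ are proper, and over $B$ the cycle $W_\q$ is the smooth bundle with fiber $\prod_i\mathbb P(\ker G_i(z)^T)$.

For each $z_0\in B$ there are isometries $N_i:\C^{\rho_i}\to\ker G_i(z_0)^T$ and $n\times\rho_i$ matrices $A_{ia}$, $a=1,\dots,d$, with
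\[
\|A_{ia}\|\le\sup_{y\ne0}\frac{\|\partial_aG_i(z_0)\,y\|}{\|G_i(z_0)\,y\|},
\]
which have the following properties. Let $y_i\in\C^{\rho_i}$ be independent standard complex Gaussian vectors, and put $\theta_i=\frac{\ii}{2\pi}\sum_{a,b}y_i^*A_{ib}^*A_{ia}y_i\,dz_a\wedge d\bar z_b$.
\begin{enumerate}
\item $\E\theta_i=\ddc L_i(z_0)$.
\item For integers $\gamma_i\ge0$ and an integrable function $h$ on the fiber over $z_0$, the integral of $h\bigwedge_i\omega_i^{\rho_i-1+\gamma_i}$ along that fiber is
\[
\E\Big[h([N_1y_1],\dots,[N_\ell y_\ell])\bigwedge_i\frac{\theta_i^{\gamma_i}}{\gamma_i!}\Big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion holds because the imposed linear equations on $v_i$ are independent at every $z\in B$.

We drop the index $i$. Let $N$ be any isometry onto $\ker G(z_0)^T$. Choose a local holomorphic frame $N(z)$ of $\ker G(z)^T$ with $N(z_0)=N$, normalized so that $N^*N(z)=I$. Put $A_a=\partial_aN(z_0)$. The columns of $A_a$ are orthogonal to $\ker G(z_0)^T$, and $G^TA_a=-(\partial_aG)^TN$ at $z_0$. Hence $A_a=-(\partial_aG\,G^+)^TN$, where $G^+$ is the pseudoinverse. This gives the bound on $\|A_a\|$.

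With $w=z-z_0$, the normalization gives
\begin{equation}\label{eq:frame}
N(z)^*N(z)=I+\sum_{a,b}w_a\bar w_b\,A_b^*A_a+O(|w|^3).
\end{equation}
The maximal minors of $N(z)$ and the complementary minors of $G(z)$ agree, up to signs and a common nonvanishing holomorphic factor. So $\ddc L=\frac12\ddc\ln\det N(z)^*N(z)$, and item 1 follows from \eqref{eq:frame}.

Now use the coordinates $(z,[y])\mapsto(z,[N(z)y])$. By \eqref{eq:frame}, at points over $z_0$ we have
\[
\ddc\ln\|N(z)y\|=\ddc\ln\|y\|+\theta/\|y\|^2 .
\]
The first term is the Fubini--Study form of the fiber, and the second involves only the $dz_a$ and $d\bar z_b$. In the power of exponent $\rho-1+\gamma$, only the term of full degree along the fiber contributes to the fiber integral. That term is $\binom{\rho-1+\gamma}{\gamma}(\theta/\|y\|^2)^\gamma$ times the uniform probability measure on the fiber. For Gaussian $y$, the norm is independent of the direction, and $\E\|y\|^{2\gamma}=\gamma!\binom{\rho-1+\gamma}{\gamma}$. Taking the product over $i$ proves item 2.
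\end{proof}

\section{Appendix: Logarithmic Potential}

A logarithmic potential on an algebraic curve may be very negative on a small set. The next lemma bounds the contribution of that set, independently of the genus and of the singularities of the curve. The proof is a level set argument in the tradition of De Giorgi.

\begin{lemma}\label{lem:curve}
Let $S$ be a compact Riemann surface and let $z:S\to\CP^d$ be a nonconstant holomorphic map. Let $u:S\to[-\infty,\infty)$ be smooth apart from finitely many logarithmic poles, and suppose that $\ddc u$ has total variation at most $K$. If the set $\{u<-M\}\cap z^{-1}(B_{2R})$ has $z^*\omega_0$-area $a<R^2/16$, then
\[
\int_{z^{-1}(B_R)}(-u-M-1)_+\,z^*\omega_0\le8\pi Ka .
\]
\end{lemma}

\begin{proof}
Lengths, areas and gradients refer to the pullback of the Euclidean metric. Let $\Omega\subset z^{-1}(B_{2R})$ be a domain with piecewise smooth boundary. By Stokes' theorem, its area is the integral over $\partial\Omega$ of a linear primitive of $\omega_0$. For a closed loop we may move the origin to a point of the loop, so a loop of length $l$ contributes at most $l^2$. Hence
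\begin{equation}\label{eq:iso}
\operatorname{area}(\Omega)\le\operatorname{length}(\partial\Omega)^2 .
\end{equation}

Let $\lambda>M$ be such that $-\lambda$ is a regular value of $u$. Let $l_\lambda$ be the length of $\{u=-\lambda\}\cap z^{-1}(B_{2R})$, and let $F_\lambda(t)$ be the area of $\{u<-\lambda\}\cap z^{-1}(B_t)$. By the coarea formula, the curve $\{u<-\lambda,\ |z|=t\}$ has length at most $F_\lambda'(t)$ for almost every $t$. So \eqref{eq:iso} gives
\[
\sqrt{F_\lambda(t)}\le l_\lambda+F_\lambda'(t)\qquad\text{for almost every }t\in(R,2R).
\]
Suppose that $\sqrt{F_\lambda(R)}>2l_\lambda$. Then the increasing function $\sqrt{F_\lambda}$ has derivative at least $1/4$ almost everywhere on $(R,2R)$. This forces $F_\lambda(2R)\ge R^2/16>a$, which is impossible. We conclude that
\begin{equation}\label{eq:level}
F_\lambda(R)\le4l_\lambda^2 .
\end{equation}

For $j\ge0$, let $S_j=\{M+j<-u<M+j+1\}$, and let $a_j$ be the area of $S_j\cap z^{-1}(B_{2R})$. The function $\chi=\min(1,(u+M+j+1)_+)$ is Lipschitz and vanishes near the poles. The Dirichlet integral is conformally invariant, and integration by parts on $S$ gives
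\[
\int_{S_j}|\nabla u|^2=-2\pi\int_S\chi\,\ddc u\le2\pi K .
\]
By \eqref{eq:level}, the coarea formula and the Cauchy--Schwarz inequality,
\[
F_{M+j+1}(R)\le4\Big(\int_{M+j}^{M+j+1}l_\lambda\,d\lambda\Big)^2\le4a_j\int_{S_j}|\nabla u|^2\le8\pi Ka_j .
\]
The integral in the statement is at most $\sum_{j\ge0}F_{M+j+1}(R)$, and $\sum_ja_j\le a$.
\end{proof}

\section{Appendix: Matrix Polynomials}

This appendix contains the four probabilistic estimates. Each concerns a single polynomial \eqref{eq:model}, so we drop the index $i$. Note that $\sigma$ is bounded above and away from zero on $\overline B$.

The first lemma is a uniform, block version of the distance estimate \cite[Proposition 5.1]{TVK}, whose truncation argument we follow. We write $y_I$ for the restriction of a vector $y$ to a set $I$ of indices.

\begin{lemma}\label{lem:dist}
There is $\kappa>0$ such that the following holds eventually. For all $z\in B$, $q\le n_*$, $y\in\C^q$ and $I\subset\{1,\dots,q\}$ with $|I|\le n^{0.7}$,
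\[
\|P^{[q]}(z)\,y\|\ge\kappa\sqrt{(n-q)/n}\;\|y_I\| .
\]
\end{lemma}

\begin{proof}
Fix $z$, $q$, a nonempty set $I$ and a unit vector $y_I$, and condition on the columns outside $I$. Let $P_I$ consist of the columns in $I$. Then $\sqrt n\,P_I(z)y_I=w+\sigma(z)\zeta$, where $w$ is deterministic and $\zeta$ has i.i.d.\ entries.

Each entry of $\zeta$ is a linear combination of independent copies of the $\xi_j$, and the coefficients form a unit vector. The squared moduli of all such combinations are uniformly integrable. Indeed, each $\xi_j$ is a bounded centered variable plus a centered variable of arbitrarily small variance, and combinations of the bounded parts have bounded fourth moments.

Let $T=\{s:|\zeta_s|>n^{0.1}\}$. Since $\E|T|\le n^{0.8}$, Chernoff's bound gives $|T|\le n^{0.9}$ except with probability $e^{-n^{0.9}}$. Condition on such a set $T$. The entries outside $T$ are independent and bounded by $n^{0.1}$, and their variance is at least $1/2$ for large $n$.

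Let $V$ be the span of $w$, of the columns of $P^{[q]}(z)$ outside $I$, and of the coordinate vectors indexed by $T$. Its codimension is at least $n-q-n^{0.9}\ge0.9(n-q)$. So $\E\dist(\zeta,V)^2\ge0.45(n-q)$. The distance to $V$ is convex and $1$-Lipschitz, and it does not depend on the entries in $T$. Item 1 of Theorem \ref{thm:tools} therefore gives
\[
\Prob\Big(\dist(\zeta,V)\le\tfrac12\sqrt{n-q}\Big)\le Ce^{-cn^{0.79}} .
\]

Take a union bound over $q$, over $I$, over an $n^{-2}$-net of unit vectors $y_I$, and over an $n^{-3}$-net of points $z'\in B$. There are $n^{O(n^{0.7})}$ choices, so the total failure probability is summable. By \eqref{eq:frob}, the lower bound on the distance from $P_I(z')y_I$ to the other columns extends from the net to all unit vectors $y_I$. This proves the lemma at the points $z'$.

In particular, singletons $I$ give $\|P^{[q]}(z')y\|\ge cn^{-0.6}\|y\|$. If $|z-z'|\le n^{-3}$, then $\|P(z)-P(z')\|\le Cn^{-2.5}$. So the estimate at $z'$ implies the estimate at $z$, with half the constant.
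\end{proof}

\begin{lemma}\label{lem:derivative}
Fix $\ve$ and let $G=P^{[n_\ve]}$. Almost surely,
\[
\max_a\ \sup_{z\in B}\ \sup_{y\neq0}\frac{\|\partial_aG(z)\,y\|}{\|G(z)\,y\|}=o(\sqrt n).
\]
\end{lemma}

\begin{proof}
Write $C_j=C_j'+C_j''$, where $C_j''$ keeps the entries of modulus greater than $n^{0.7}$. The following three facts hold almost surely.

First, the entries of $\E C_j'$ have modulus at most $n^{-0.7}$. Item 3 of Theorem \ref{thm:tools} then gives $\|C_j'\|\le n^{0.75}$ for large $n$.

Second, the matrices $C_j''$ have $O(n^{0.6})$ nonzero entries in expectation. By Chernoff's bound, for large $n$ these entries lie in a set $I$ of at most $n^{0.7}$ columns. We keep in $I$ only the indices up to $n_\ve$.

Third, $\|C_j''\|_F=o(n)$. This follows from the strong law of large numbers for $|\xi_j|^2\mathbf 1_{|\xi_j|>K}$, on letting $K\to\infty$.

Consequently, uniformly on $B$,
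\[
\|\partial_aG(z)y\|\le Cn^{0.25}\|y\|+o(\sqrt n)\,\|y_I\| .
\]
Lemma \ref{lem:dist} holds for all index sets simultaneously, so it applies to the random set $I$ and gives $\|y_I\|\le C\ve^{-1/2}\|G(z)y\|$. Splitting all the indices into $O(n^{0.3})$ blocks, it also gives $\|y\|\le C\ve^{-1/2}n^{0.15}\|G(z)y\|$. The ratio in the statement is thus at most $C\ve^{-1/2}(n^{0.4}+o(\sqrt n))$.
\end{proof}

We identify the potential by comparing a determinant with its second moment; a comparison of this kind is also the basis of \cite{HS}. The concentration argument is that of \cite{GZ}.

\begin{lemma}\label{lem:potential}
The functions $U_n$ in \eqref{eq:Un} are uniformly bounded and equicontinuous on $B$. For fixed $\ve$ and $G=P^{[n_\ve]}$, eventually
\[
\sup_{z\in B}\Big|\frac1{2n}\ln\det G(z)^*G(z)-U_n(z)\Big|\le C\ve\ln(1/\ve).
\]
\end{lemma}

\begin{proof}
Let $\Phi(t)$ be the expression in braces in \eqref{eq:Un}. Then
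\begin{equation}\label{eq:Phi}
-1\le\Phi'(t)\le1/t-1 .
\end{equation}
So the supremum may be restricted to $t\le1$, and restricting it to $[\ve,2]$ changes it by at most $\ve$. For $t$ in this interval, $\Phi(t)$ is bounded and Lipschitz in $z$, with constants that depend on $\ve$ but not on $n$. This proves the first assertion.

\medskip
\emph{The second moment.}
Fix $z$, and put $b=n-n_\ve$ and $\hat D=D^{[n_\ve]}(z)$. Then $G=\hat D+\sigma n^{-1/2}Y$, where $Y$ has i.i.d.\ entries with zero mean and unit variance. Distinct multilinear monomials in these entries are orthogonal. Let $E_j$ be the sum of the squared moduli of the $j\times j$ minors of $\hat D$. The Cauchy--Binet formula gives
\begin{equation}\label{eq:second}
\E\det G^*G=\sum_{j=0}^{n_\ve}\frac{(n-j)!}{b!}\Big(\frac{\sigma^2}n\Big)^{n_\ve-j}E_j
=\frac{n^{b+1}}{b!\,\sigma^{2b}}\int_0^\infty e^{-nt}\det(\hat D\hat D^*+t\sigma^2I_n)\,dt .
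\end{equation}

The logarithm of the prefactor is $O(n\ve\ln(1/\ve))$. The integrand is at most $e^{n\Phi(t)}$, so by \eqref{eq:Phi} the integral is at most $Ce^{2nU_n}$. In the other direction, \eqref{eq:Phi} provides an interval of length $\ve$ in $[\ve,2]$ on which $\Phi\ge2U_n-3\ve$. On that interval, deleting the last columns of $D$, at most $b+d$ in number, lowers the log-determinant by at most $(b+d)\ln(C/\ve)$. Therefore, for large $n$,
\begin{equation}\label{eq:annealed}
\big|\ln\E\det G^*G-2nU_n(z)\big|\le Cn\ve\ln(1/\ve).
\end{equation}

\medskip
\emph{Regularization.}
Let $f(G)=\ln\det(G^*G+\ve^2I)$. The sum $\sum_js_j(G)^{-2}$ equals the sum of the inverse squared distances from each column to the span of the others. By Lemma \ref{lem:dist} it is eventually at most $Cn/\ve$ on $B$. Hence
\begin{equation}\label{eq:reg}
0\le f(G)-\ln\det G^*G\le\ve^2\sum_js_j(G)^{-2}\le C\ve n .
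\end{equation}
The function $s\mapsto\ln(s^2+\ve^2)$ is $\ve^{-1}$-Lipschitz, so the Hoffman--Wielandt inequality gives
\begin{equation}\label{eq:lip}
|f(G)-f(G')|\le\ve^{-1}\sqrt n\,\|G-G'\|_F .
\end{equation}
By \eqref{eq:frob}, the functions $z\mapsto f(G(z))/n$ are eventually $C/\ve$-Lipschitz. As the $U_n$ are equicontinuous, it suffices to show, for each point $z$ of a fixed finite net, that eventually
\[
|f(G(z))-2nU_n(z)|\le Cn\ve\ln(1/\ve).
\]

\medskip
\emph{The two bounds.}
The upper bound follows from Markov's inequality applied to $\det G^*G$, together with \eqref{eq:annealed} and \eqref{eq:reg}.

For the lower bound, replace each $\xi_j$ by a bounded function $\tilde\xi_j$ of $\xi_j$, with zero mean, unit variance and $\E|\xi_j-\tilde\xi_j|^2\le\ve^4$. Call the resulting matrix $\tilde G$. By the strong law and \eqref{eq:lip}, eventually $|f(G)-f(\tilde G)|\le C\ve n$.

Let $h$ be the even function with $h(0)=0$ and $h''(s)=2/(s^2+\ve^2)$. Both $h(s)$ and $h(s)+\ln(s^2+\ve^2)$ are even, convex and $C/\ve$-Lipschitz. The sum of such a function over the singular values is a convex function of the matrix. So $f(\tilde G)$ is a difference of two convex, $C/\ve$-Lipschitz functions of the independent bounded entries of the corresponding matrix $\tilde Y$.

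By item 1 of Theorem \ref{thm:tools}, $f(\tilde G)-\E f(\tilde G)$ is subgaussian, with a constant independent of $n$. Thus, eventually,
\[
f(\tilde G)\ge\E f(\tilde G)-\sqrt n\ge\ln\E e^{f(\tilde G)}-2\sqrt n\ge\ln\E\det\tilde G^*\tilde G-2\sqrt n .
\]
Formula \eqref{eq:second} has the same value for $\tilde G$ as for $G$, so \eqref{eq:annealed} completes the proof.
\end{proof}

The last lemma adapts the treatment of ``rich'' vectors in \cite{TV}. The failure probability is exponentially small, which is what allows uniformity in $z$. We need this uniformity because the eigenvalues themselves depend on the matrix.

\begin{lemma}\label{lem:LO}
For every $A>0$ there is $A'>0$ such that eventually $P^{[n_*]}$ has the following property. For every $z\in B$, every unit vector $v$ with $v^TP^{[n_*]}(z)=0$, and every column $x$ of $P$ of index greater than $n_*$,
\[
\Prob_x\big(|v^Tx(z)|\le n^{-A'}\big)\le n^{-A}.
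\]
Here the probability is taken over the column $x$ alone.
\end{lemma}

\begin{proof}
For small $c>0$, the compact sets $K_j=\{z\in\overline B:|p_j(z)|\ge c\}$ cover $B$. Fix $j$, and let $\mathcal Q_\beta$ refer to $\xi_j$. Put
\[
\eta=1/10,\qquad g=\lceil A/\eta\rceil,\qquad\beta_s=n^{-2s-2}\quad(s=0,\dots,g).
\]
It suffices to prove that eventually $\mathcal Q_{\beta_g}(v)<n^{-A}$ for all the kernel vectors $v$ at all points $z\in K_j$. The lemma then follows with $A'=2g+3$, by conditioning on the coefficients of $x$ other than the $j$th.

Suppose that $\mathcal Q_{\beta_g}(v)\ge n^{-A}$. The numbers $\mathcal Q_{\beta_s}(v)$ are nonincreasing in $s$ and lie in $[n^{-A},1]$. So there is $s\in\{1,\dots,g\}$ with $\mathcal Q_{\beta_{s-1}}(v)\le n^\eta\mathcal Q_{\beta_s}(v)$. Consequently $v$ belongs to one of the boundedly many classes
\[
\mathcal S=\big\{v:\ \|v\|=1,\ \ \mathcal Q_{\beta_s}(v)\ge p,\ \ \mathcal Q_{\beta_{s-1}}(v)\le n^{2\eta}p\big\},\qquad p\in\{1,n^{-\eta},\dots,n^{-g\eta}\}.
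\]
By item 4 of Theorem \ref{thm:tools}, such a class has a $2\beta_s$-net in the $\ell^\infty$ norm, made of its own elements, with at most $n^{(-1/2+\eta)n}p^{-n}+e^{o(n)}$ points. Choose also a $\beta_s$-net in $K_j$, with $n^{O(1)}$ points.

Let $M(z)=\sqrt n\,P^{[n_*]}(z)/p_j(z)$. It is the sum of $C_j^{[n_*]}$ and a matrix independent of $C_j$. On the event \eqref{eq:frob}, the norm of $M$ and its Lipschitz constant on $K_j$ are at most $Cn$. So if $v\in\mathcal S$ and $v^TM(z)=0$, some pair $(z',v')$ of net points satisfies
\[
\|v'^TM(z')\|\le Cn^{3/2}\beta_s\le\beta_{s-1}.
\]

For a fixed pair, condition on the other coefficient matrices. The $n_*$ entries of $v'^TM(z')$ are then independent, so this event has probability at most $\mathcal Q_{\beta_{s-1}}(v')^{n_*}$. We have $\mathcal Q_{\beta_{s-1}}(v')\le n^{2\eta}p$ because $v'\in\mathcal S$. We also have $\mathcal Q_{\beta_{s-1}}(v')\le1-c$, because $v'$ has a coordinate of modulus at least $n^{-1/2}$ and $\xi_j$ is not constant. The union bound is therefore
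\[
n^{O(1)}\Big(n^{(-1/2+3\eta)n}\,p^{-(n-n_*)}+e^{o(n)}(1-c)^{n_*}\Big).
\]
Since $p^{-(n-n_*)}=n^{O(n^{0.99})}=e^{o(n)}$, this is exponentially small. The Borel--Cantelli lemma and \eqref{eq:frob} finish the proof.
\end{proof}

\end{document}
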